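# Entropy classifies ergodic transformations up to Shannon orbit equivalence, with the sharp threshold for integer lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two free ergodic $\mathbb Z$-actions are Shannon orbit equivalent if and only if they have the same entropy. More generally, free ergodic actions of $\mathbb Z^n$ and $\mathbb Z^m$ have the same entropy if and only if they admit an orbit equivalence whose two cocycles have information functions in $L^{1/n}$ and $L^{1/m}$. Below this threshold all actions are equivalent, and above it entropy is not a complete invariant. It follows that Shannon orbit equivalence is transitive on ergodic $\mathbb Z$-actions but not in general. We also show that no word-length integrability condition gives such a classification. This answers a question of Delabie, Koivisto, Le Maître and Tessera.

## 1. Introduction

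All actions preserve a probability measure on a standard Borel space. Let $T$ be a free $\mathbb Z^n$-action on $(X,\mu)$ and $T'$ a free $\mathbb Z^m$-action on $(X',\mu')$. An orbit equivalence $\Phi:X\to X'$ has two cocycles, defined by
$$\Phi(T^gx)=T'^{\,\kappa(g,x)}\Phi(x),\qquad \Phi^{-1}(T'^{\,h}x')=T^{\kappa'(h,x')}\Phi^{-1}(x').$$
By Dye's theorem, all free ergodic actions of these groups are orbit equivalent. Quantitative orbit equivalence asks what survives when the cocycles must be small. A cocycle is *$\varphi$-integrable* if for each $g$ the function $\varphi(|\kappa(g,\cdot)|/C_g)$ is integrable for some $C_g>0$ [DKLT]. An orbit equivalence is *Shannon* if all the variables $\kappa(g,\cdot)$ and $\kappa'(h,\cdot)$ have finite Shannon entropy [KL1].

### Previous results

When the actions may be chosen freely, the possible integrability between $\mathbb Z^n$ and $\mathbb Z^m$ is well understood. The critical exponent was found in [DKLT], the endpoint was excluded by Correia [Co1], and the iterated-logarithmic thresholds were found by Jiao [Ji]. Much less is known about which *given actions* are equivalent.

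On the rigidity side, integrable orbit equivalence of ergodic $\mathbb Z$-actions is flip conjugacy [Be]. Austin [Au1] proved that integrable orbit equivalence preserves entropy. Kerr and Li [KL1, KL2] extended this to Shannon orbit equivalence, in particular for all integer lattices.

On the flexibility side, Kerr and Li [KL2] showed that every $\mathbb Z$-odometer is Shannon orbit equivalent to the universal odometer. They left open whether the relation is transitive. Correia [Co2] asked which systems are Shannon orbit equivalent to the universal odometer, and found many of rank one. Further examples appear in [CJLT, OQ, Co3]. The strongest classification results are that any two $\mathbb Z$-odometers (Naryshkin and Petrakos [NP]), and indeed any two rank-one transformations (Correia and Petrakos [CP]), are $\varphi$-integrably orbit equivalent for every sublinear $\varphi$, and hence Shannon orbit equivalent.

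Equality of entropy also has a description in the theory of restricted orbit equivalence [KR]. That relation is defined through sequences of full-group perturbations, rather than by a condition on the cocycles.

### New results

**Theorem A.** *Two free ergodic $\mathbb Z$-actions are Shannon orbit equivalent if and only if they have the same entropy, finite or infinite.*

In particular, the systems in Correia's question are exactly those of entropy zero. Every ergodic transformation of positive entropy is Shannon orbit equivalent to a Bernoulli shift.

Theorem A is a case of a threshold theorem for all lattices. The *information function* of a countably valued random variable $c$ is
$$I_c(x)=-\log\mu\{y:c(y)=c(x)\}.$$
A *gauge* is a nondecreasing function $\omega:[0,\infty)\to[0,\infty)$. We say that $\kappa$ has *finite $\omega$-information* if $\int\omega(I_{\kappa(e_i,\cdot)})\,d\mu<\infty$ for each standard generator $e_i$. The Shannon condition is the case $\omega(t)=t$.

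**Theorem B.** *Let $n,m\ge1$, let $T,T'$ be free ergodic actions of $\mathbb Z^n,\mathbb Z^m$, and let $\omega,\omega'$ be gauges.*

1. *If $\omega(t)=o(t^{1/n})$ and $\omega'(t)=o(t^{1/m})$, there is an orbit equivalence for which $\kappa$ has finite $\omega$-information and $\kappa'$ has finite $\omega'$-information.*
2. *The following are equivalent:*
   - *(a) $h(T)=h(T')$;*
   - *(b) there is an orbit equivalence for which $\kappa$ has finite $t^{1/n}$-information and $\kappa'$ has finite $t^{1/m}$-information;*
   - *(c) there is an orbit equivalence for which $\kappa$ has finite $t^{1/n}$-information.*
3. *If $\omega(t)/t^{1/n}\to\infty$, there is a free ergodic $\mathbb Z^n$-action of entropy zero that has no orbit equivalence to a free $\mathbb Z^m$-odometer for which $\kappa$ has finite $\omega$-information.*

The implication (c)⇒(a) strengthens the theorems of Austin and Kerr–Li for lattices. It restricts only one cocycle, and for $n\ge2$ that cocycle may have infinite entropy.

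**Corollary C.**

1. *Entropy is a complete invariant of Shannon orbit equivalence between free ergodic $\mathbb Z^n$-actions and $\mathbb Z^m$-actions if and only if $n=m=1$.*
2. *Shannon orbit equivalence is transitive on free ergodic $\mathbb Z$-actions. It is not transitive on the class of free ergodic actions of $\mathbb Z$ and $\mathbb Z^2$.*
3. *An orbit equivalence from a free ergodic $\mathbb Z^n$-action to a free $\mathbb Z^m$-action preserves entropy as soon as $\kappa$ is $(\log(1+t))^{1/n}$-integrable.*

Our last result shows that information cannot be replaced by word length in the classification.

**Theorem D.** *Let $\Gamma$ be an infinite finitely generated amenable group, $\Gamma\curvearrowright Y$ a free ergodic action, and $\varphi$ an unbounded gauge. There is a free ergodic action $\Gamma\curvearrowright X$ with the same entropy as $Y$ such that no orbit equivalence $X\to Y$ has both cocycles $\varphi$-integrable.*

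It was asked in [DKLT, §1.2] whether a single unbounded $\varphi$ makes all free ergodic actions of $\Gamma$ $\varphi$-integrably orbit equivalent. Theorem D gives a negative answer for every such $\Gamma$.

### Method

Austin's weak Pinsker theorem splits common Bernoulli factors off two actions of equal entropy, leaving remainders of entropy $\varepsilon$. We describe blocks of volume $N$ in the remainders by $e^{O(\varepsilon N)}$ labels. Inside much larger blocks we match equal labels, using about $e^{O(\varepsilon N)}$ translations, and carry the Bernoulli coordinates along. This changes the cocycle only on block boundaries, which have density about $N^{-1/n}$. The cost is about $N^{-1/n}(\varepsilon N)^{1/n}=\varepsilon^{1/n}$, however long the translations are.

The limit is an approximate intertwining, as in [NP]. The matching resembles the rejection sampling of [HJMR]. Section 4 develops the sparse connectivity idea of [Au1, KL1], with a summation over dyadic scales like the one in [Ji]. The example in Section 6 is modelled on constructions of Feldman [Fe] and Vershik [Ve].

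## 2. Preliminaries

We identify partitions with random variables and write $H_2$ for binary entropy. For a variable $c$ and a set $E$, let $c^E$ equal $c$ on $E$ and a new symbol $*$ elsewhere. Gibbs' inequality gives, for every probability vector $q$,
$$H(c^E)\le H_2(\mu(E))+\int_E-\log q(c)\,d\mu. \tag{1}$$
If $E$ is a union of level sets of $c$, then $-(1-p)\log(1-p)\le p$ gives
$$H(c^E)\le\int_E(1+I_c)\,d\mu. \tag{2}$$
We also use Fano's inequality. If a variable with $q$ values can be guessed from a $\sigma$-algebra with error probability at most $\varepsilon\le1/2$, then its conditional entropy is at most $H_2(\varepsilon)+\varepsilon\log q$.

For $0<\eta<1$, let $\mathsf N_c(\eta)$ be the least cardinality of a set $V$ with $\mu(c\notin V)\le\eta$.

**Lemma 1.** *Let $\omega$ be a gauge with $\omega(t)=O(1+t)$. If $\omega(4\log r(c))$ is integrable for some injective numbering $r\ge1$ of the values of $c$, then $\omega(I_c)$ is integrable. This holds in particular if*
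$$\int_0^1\omega(4\log \mathsf N_c(\eta))\,d\eta<\infty.$$

*Proof.* Put $U=e^{I_c}/r(c)^2$. Then $\int U\le\sum j^{-2}$ and $I_c\le2\log r(c)+U$. Hence $\omega(I_c)\le\omega(4\log r(c))+\omega(2U)$. If $r$ numbers the values by decreasing probability, then $r(c)$ has the same law as $\mathsf N_c$ under Lebesgue measure. ∎

A *box* is a set $K=\prod_i[0,a_i)\cap\mathbb Z^n$. A *tower* of shape $K$ and base $B$ is a disjoint family $(T^uB)_{u\in K}$. Its *blocks* are the sets $T^Kx$ with $x\in B$.

**Lemma 2.** *Let $T$ be free and ergodic.*

1. *Given a box $K$, a finite partition $P$ and $0<b<1/|K|$, there is a tower of shape $K$ whose base has measure $b$ and is independent of $P$.*
2. *For bounded $f$, the quantity $\int_B\big|\sum_{u\in K}\big(f(T^ux)-\int f\big)\big|\,d\mu$ tends to zero as the sides of $K$ tend to infinity, uniformly over towers of shape $K$.*

*Proof.* (1) By Rokhlin's lemma, take a tower with a much larger box that covers almost all of $X$. Split it into columns according to $P$-names, and split each column into $|K|$ equal subcolumns. Tile these by translates of $K$, using each of the $|K|$ lattice offsets once. The corners of the complete tiles meet each atom $p$ in measure as close as we wish to $\mu(p)/|K|$. Trim this intersection to measure $b\mu(p)$.

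(2) The quantity is at most $\|f-\int f\|_1$. Replacing $f$ by its average over a fixed box changes the quantity by $o(1)$. Apply the mean ergodic theorem. ∎

We use three known theorems about free ergodic $\mathbb Z^n$-actions.

- **Shannon–McMillan** (see [OW2]). Let $P$ be a finite partition and $\delta,\gamma>0$. If the sides of $K$ are long enough, some set of at most $e^{(h(T,P)+\gamma)|K|}$ names $(P(T^ux))_{u\in K}$ has probability greater than $1-\delta$.
- **Ornstein's theorem** (see [OW2]). Bernoulli actions of equal entropy, finite or infinite, are isomorphic.
- **Weak Pinsker theorem** [Au2]. For every $\varepsilon>0$, the action is isomorphic to the product of a Bernoulli action and an action of entropy less than $\varepsilon$.

## 3. Constructing the orbit equivalence

We prove Theorem B(1) and the implication (a)⇒(b) together. We call the second the *critical case*, and in it we put $\omega(t)=t^{1/n}$ and $\omega'(t)=t^{1/m}$.

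The construction is symmetric. Each definition or assertion about $X$ has a mirror image for $X'$, denoted with primes and with $n$ and $m$ exchanged.

### 3.1 Splittings and boxes

Put $X_0=X$ and $X'_0=X'$. We fix splittings of actions
$$X_{k-1}=A_k^{\mathbb Z^n}\times X_k,\qquad X'_{k-1}=A_k^{\mathbb Z^m}\times X'_k\qquad(k\ge1).$$
The probability space $A_k$ is the same on both sides, and $X_k,X'_k$ are free and ergodic. In the critical case we also require
$$h(X_k)=h(X'_k)\le2^{-k}. \tag{3}$$

For Theorem B(1), or if both entropies are zero, let each $A_k$ be a point. Otherwise let $h_0$ be the common entropy, and choose $h_0>h_1>h_2>\dots>0$ with $h_k\le2^{-k}$ for $k\ge1$. Let $A_k$ have entropy $h_{k-1}-h_k$. Inductively, write $X_{k-1}$ as a Bernoulli action times an action $W$ with $h(W)<h_k$. By Ornstein's theorem, the Bernoulli factor is the product of $A_k^{\mathbb Z^n}$ and a Bernoulli action of entropy $h_k-h(W)>0$. Let $X_k$ be the product of the latter with $W$. It is free and ergodic, and has entropy $h_k$.

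With $\mathbf A_k=A_1\times\dots\times A_k$, we have $X=\mathbf A_k^{\mathbb Z^n}\times X_k$. We regard functions on $X_k$ as functions on $X$. We also fix Borel embeddings of $X$ and $X'$ in $\{0,1\}^{\mathbb N}$, so that we can speak of the *digits* of a point.

Next we choose compatible boxes in the two lattices. For large $s$, take distinct primes $s_{ij}\in[s,2s]$, for $i\le n$ and $j\le m$. Let $K\subset\mathbb Z^n$ have sides $\prod_js_{ij}$ and let $K'\subset\mathbb Z^m$ have sides $\prod_is_{ij}$. We call $(K,K')$ a *box pair*. Both boxes have volume $N=\prod s_{ij}$, and the sides of $K$ are at least $2^{-m}N^{1/n}$.

By the Chinese remainder theorem there are homomorphisms
$$\chi:\mathbb Z^n\to\mathbb Z/N,\qquad \chi':\mathbb Z^m\to\mathbb Z/N,$$
given by reduction modulo the sides, that restrict to bijections on $K$ and $K'$. Each fibre of $\chi'$ meets $K'-K'$ in at most $2^m$ points.

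### 3.2 Stages

*Stage $k$* consists of a box pair $(K_k,K'_k)$ of volume $N_k$, a finite set $L_k$, and the following data.

**Labelled towers.** There are towers of shapes $K_k,K'_k$ in $X_k,X'_k$, with bases $B_k,B'_k$ of measure $1/(N_k+1)$. There are labellings $\ell_k:B_k\to L_k$ and $\ell'_k:B'_k\to L_k$ with the same law. They define a map
$$\xi_k:X\to\Omega_k:=(L_k\times\mathbf A_k^{K_k}\times K_k)\sqcup\{*\}.$$
For $x\in B_k$ and $u\in K_k$, put $\xi_k(T^ux)=(\ell_k(x),w,u)$, where $w$ lists the $\mathbf A_k$-symbols on the block $T^{K_k}x$. Off the tower put $\xi_k=*$.

Give $\Omega_k$ the law of $\xi_k$. Away from $*$, the three coordinates are independent, $w$ has the product law, and $u$ is uniform.

**A correspondence between blocks.** There is a Borel bijection $\Theta_k:\Omega_k\to\Omega'_k$ with $\Theta_k(*)=*$ and
$$\Theta_k(\ell,w,u)=(\ell,\theta_\ell(w),\pi_{\ell,w}(u)). \tag{4}$$
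Each $\theta_\ell:\mathbf A_k^{K_k}\to\mathbf A_k^{K'_k}$ is a measure-preserving bijection, and each $\pi_{\ell,w}:K_k\to K'_k$ is a bijection. Thus $\Theta_k$ preserves measure, and its inverse has the same form. Mirror statements use $\Theta_k^{-1}$.

The approximate cocycle $c_{k,i}:\Omega_k\to\mathbb Z^m$ is
$$c_{k,i}(\ell,w,u)=\pi_{\ell,w}(u+e_i)-\pi_{\ell,w}(u)\quad\text{if }u+e_i\in K_k.$$
This value is nonzero. At all other points, including $*$, put $c_{k,i}=0$. Finally, put
$$M_k=10\cdot2^{n+m}N_k^6(|L_k|+1)^2.$$

**Proposition 3.** *There are stages $k=1,2,\dots$ and Borel maps $\alpha_k:\Omega_{k+1}\to\Omega_k$ and $\alpha'_k:\Omega'_{k+1}\to\Omega'_k$ satisfying the following statements and their mirror images.*

- **(P1)** *$\alpha'_k\Theta_{k+1}=\Theta_k\alpha_k$. Also $c_{k+1,i}=c_{k,i}\circ\alpha_k$ wherever the right side is nonzero.*
- **(P2)** *$\mu(\alpha_k\xi_{k+1}\ne\xi_k)\le1/N_k$.*
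- **(P3)** *Outside a set of measure $2^{-k}$, the first $k$ digits of $x$ agree with a function of $\xi_{k+1}(x)$.*
- **(P4)** *$\mathsf N_{c_{k+1,i}}(\eta)\le M_k/\eta^2$ for $0<\eta<1$.*
- **(P5)** *$N_{k+1}\ge2^{nm}N_k$ and $\sum_kN_k^{-1/n}\,\omega(8\log(4M_k))<\infty$.*

The essential point is that the bound in (P4) does not depend on $N_{k+1}$.

### 3.3 Proof of Proposition 3

At stage 1, take any box pair, any towers of the required measure, and a single label. Define $\Theta_1$ by reindexing along a bijection $K_1\to K'_1$.

Suppose stage $k$ is given. We choose a small $\delta>0$, and then a box pair $(K,K')=(K_{k+1},K'_{k+1})$ of large volume $N=N_{k+1}$. Constants in $O(\delta)$ depend only on stage $k$.

**Step 1: the new towers.** Let $f$ equal $\ell_k$ on $B_k$ and $*$ elsewhere. It is a function on $X_k=A_{k+1}^{\mathbb Z^n}\times X_{k+1}$. Choose a finite set $F\subset\mathbb Z^n$ and a finite partition $P$ of $X_{k+1}$ such that, outside a set of measure $\delta$:

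- $f(x)$ agrees with a function of $P(x)$ and the $A_{k+1}$-symbols of $x$ on $F$;
- the first $k$ digits of $x$ agree with a function of $P(x)$ and the $\mathbf A_{k+1}$-symbols of $x$ on $F$.

Choose $F'$ and $P'$ in the same way. For large $N$, the Shannon–McMillan theorem gives a set of typical $P$-names over $K$, of probability greater than $1-\delta$. By Lemma 2, take a base $B_{k+1}\subset X_{k+1}$ of measure $1/(N+1)$ that is independent of the $P$-name over $K$. On this base, let $\nu$ be that name when it is typical, and one extra symbol otherwise. Define $\nu'$ on $B'_{k+1}$ likewise.

Let $L_{k+1}$ be the product of the ranges of $\nu$ and $\nu'$. The spaces are nonatomic, so we can choose $\ell_{k+1}$ with first coordinate $\nu$, and $\ell'_{k+1}$ with second coordinate $\nu'$, both distributed as the product of the laws of $\nu$ and $\nu'$. For large $N$ we can arrange that
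$$\log|L_{k+1}|\le\big(h(T,P)+h(T',P')+2^{-k-1}\big)N.$$

In the critical case, (3) then gives $\log(4M_{k+1})\le7\cdot2^{-k-1}N$ for large $N$. So term $k+1$ of the series in (P5) is at most $(56\cdot2^{-k-1})^{1/n}$. In the case of Theorem B(1), we have $\log(4M_{k+1})\le CN$ with $C$ independent of $N$. Since $\omega(t)=o(t^{1/n})$, that term is at most $2^{-k}$ for large $N$. This ensures (P5).

Index the $A_{k+1}$-symbols of a block by $\mathbb Z/N$, using $\chi$ on one side and $\chi'$ on the other. Write a point of $\Omega_{k+1}\setminus\{*\}$ as $(z,w,u)$, where
$$z\in L_{k+1}\times A_{k+1}^{\mathbb Z/N},\qquad w\in\mathbf A_k^K,\qquad u\in K.$$
The variable $z$ has the same law on both sides. We write $\mathbb E$ for expectation in $z$.

For large $N$, all $x$ outside a set of measure $3\delta$ lie in a block with a typical name, have a position $u$ with $u+F\subset K$, and satisfy the two approximations above. This gives (P3) if $3\delta\le2^{-k}$. It also gives a function $\hat f(z,u)$, with values in $L_k\cup\{*\}$, that equals $f(x)$ for those $x$.

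**Step 2: cutting the new blocks into old ones.** Fix $z$. A *candidate* with label $\ell\in L_k$ is a set $v+K_k\subset K$ with $\hat f(z,v)=\ell$. Discard every candidate that meets another candidate. Let $b_\ell(z)$ be the number of survivors with label $\ell$, and define $b'_\ell(z)$ in $K'$ likewise.

Discard further candidates, in lexicographic order, until each side has $\min(b_\ell,b'_\ell)$ with label $\ell$. Call the remaining candidates *tiles*. Make each uncovered site a singleton with label $*$. Tiles and singletons are called *pieces*, and $v$ is the *corner* of the piece $v+K_k$ or $\{v\}$. Since $|K|=|K'|$ and $|K_k|=|K'_k|$, the two sides have equally many pieces with each label, including $*$.

If $v+K_k$ is a tile with label $\ell$, put
$$\alpha_k(z,w,v+u)=(\ell,w_v,u)\quad(u\in K_k),\qquad\text{where } w_v=(w(v+u))_{u\in K_k}.$$
At all other points put $\alpha_k=*$.

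We verify (P2). Let $F_1=K_k-K_k-K_k$. Let $E$ be the set of $x$ with $\xi_{k+1}(x)=(z,w,u)\neq *$ such that
$$u+F_1\subset K\quad\text{and}\quad \hat f(z,u+g)=f(T^gx)\ \text{ for all }g\in F_1.$$
For large $N$, we have $\mu(X\setminus E)=O(\delta)$. The true stage-$k$ blocks are disjoint, so each $x\in E$ has two properties:

- If $x$ lies in a true stage-$k$ block, that block, with its true label, survives the first discarding.
- The position of $x$ is the corner of a survivor with label $\ell$ if and only if $f(x)=\ell$.

By the second property and Lemma 2(2), for large $N$,
$$\mathbb E\,|b_\ell/N-\mu(f=\ell)|=O(\delta).$$
The mirror estimate also holds, and $\mu(f=\ell)=\mu'(f'=\ell)$. Hence $\mathbb E|b_\ell-b'_\ell|=O(\delta)N$, and the second discarding affects a set of measure $O(\delta)$. The complement of the stage-$k$ tower has measure $1/(N_k+1)$, so the first property gives
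$$\mu(\alpha_k\xi_{k+1}\ne\xi_k)\le\frac1{N_k+1}+O(\delta).$$
This is at most $1/N_k$ for small $\delta$.

**Step 3: matching the pieces by few translations.** Put $\lambda=|L_k|+1$. We choose $t_1,t_2,\dots\in\mathbb Z/N$, *independent of $z$*, and match pieces in rounds. In round $j$, match every pair of still unmatched pieces, one in $K$ and one in $K'$, that have the same label and whose corners satisfy
$$\chi'(v')=\chi(v)+t_j.$$
No piece belongs to two such pairs.

After $j$ rounds, the two sides have the same number $y_\ell(z)$ of unmatched pieces with each label $\ell\in L_k\cup\{*\}$. Put $r_j=N^{-1}\mathbb E\sum_\ell y_\ell$. Each pair of unmatched pieces with equal labels would be matched by exactly one value of $t_{j+1}$. Averaged over that value, the expected number of new matches is therefore
$$\frac1N\,\mathbb E\sum_\ell y_\ell^2\ \ge\ \frac{Nr_j^2}{\lambda},$$
by Cauchy–Schwarz. Choose $t_{j+1}$ doing at least as well as the average. Then $r_{j+1}\le r_j-r_j^2/\lambda$. So $1/r_{j+1}\ge1/r_j+1/\lambda$ as long as $r_{j+1}>0$, and
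$$r_j\le\lambda/j. \tag{5}$$
For almost every $z$, all pieces are eventually matched. For the remaining $z$, use the lexicographically first label-preserving matching.

Define $\Theta_{k+1}(z,w,u)=(z,w',\pi(u))$ as follows. If tiles $v+K_k$ and $v'+K'_k$ with label $\ell$ are matched, use the stage-$k$ maps to put
$$w'_{v'}=\theta_\ell(w_v),\qquad \pi(v+u)=v'+\pi_{\ell,w_v}(u)\quad(u\in K_k).$$
If singletons $v$ and $v'$ are matched, put $w'(v')=w(v)$ and $\pi(v)=v'$.

The pieces and their matching depend only on $z$. For fixed $z$, the map $w\mapsto w'$ is therefore a product of measure-preserving bijections. So $\Theta_{k+1}$ has the form (4). Property (P1) is immediate from the definition. The inverse $\Theta_{k+1}^{-1}$ is obtained from $\Theta_k^{-1}$ by the same procedure, with translations $-t_j$.

**Step 4: counting cocycle values.** Put $\Delta(u)=\chi'(\pi(u))-\chi(u)$. If the piece containing $u$ is matched within $j$ rounds, then
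$$\Delta(u)\in\{t_1,\dots,t_j\}+\chi'(K'_k)-\chi(K_k).$$
This set has at most $jN_k^2$ elements and does not depend on $(z,w)$. By (5), the piece containing $u$ is unmatched after $j$ rounds with probability at most $N_k\lambda/j$. When $u+e_i\in K$, we have
$$\chi'\big(c_{k+1,i}(z,w,u)\big)=\chi(e_i)+\Delta(u+e_i)-\Delta(u),$$
because $\chi$ and $\chi'$ are homomorphisms. Moreover $c_{k+1,i}\in K'-K'$.

Thus, outside a set of probability $2N_k\lambda/j$, the variable $c_{k+1,i}$ takes at most $1+2^mj^2N_k^4$ values. Taking $j=\lceil2N_k\lambda/\eta\rceil\le3N_k\lambda/\eta$ gives (P4). ∎

### 3.4 Passing to the limit

By (P2) and Borel–Cantelli, for almost every $x$ we have $\alpha_k\xi_{k+1}(x)=\xi_k(x)$ for all large $k$. Hence
$$\bar\xi_k=\lim_{l\to\infty}\alpha_k\cdots\alpha_{l-1}\xi_l$$
exists almost everywhere, as an eventually constant sequence. It satisfies $\bar\xi_k=\alpha_k\bar\xi_{k+1}$, and $\bar\xi_k(x)=\xi_k(x)$ for all large $k$.

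The variables $\Theta_l\xi_l$ and $\xi'_l$ have the same law. Apply $\alpha'_k\cdots\alpha'_{l-1}$, use (P1), and let $l\to\infty$. It follows that $\Theta_k\bar\xi_k$ and $\bar\xi'_k$ have the same law. In both sequences
$$(\Theta_k\bar\xi_k)_{k\ge1}\qquad\text{and}\qquad(\bar\xi'_k)_{k\ge1},$$
each term determines the earlier ones through the maps $\alpha'_k$. So the two sequences have the same joint law.

By (P3) and Borel–Cantelli, there is a conull subset of $X$ on which
$$\xi_k(x)=\xi_k(y)\text{ for all large }k\quad\Longrightarrow\quad x=y. \tag{6}$$
The same holds in $X'$. Thus both sequences are Borel maps that are injective on conull sets, so they are isomorphisms onto the same probability space. We obtain a measure isomorphism $\Phi:X\to X'$ such that, for almost every $x$,
$$\xi'_k(\Phi x)=\Theta_k\xi_k(x)\quad\text{for all large }k. \tag{7}$$

Fix $i$ and write $c_k=c_{k,i}\circ\xi_k$. Then $\mu(c_k=0)\le N_k^{-1}+2^mN_k^{-1/n}$. By (P1), (P2) and the growth of $N_k$, the sequence $c_k(x)$ is eventually equal to a nonzero value $c(x)$ for almost every $x$, and
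$$\mu(c\ne c_k)\le\beta_k:=2^{m+2}N_k^{-1/n}. \tag{8}$$

For almost every $x$ and all large $k$, write $\xi_k(x)=(\ell,w,u)$. Then $u+e_i\in K_k$, and (7) gives
$$\xi'_k(\Phi T^{e_i}x)=\big(\ell,\theta_\ell(w),\pi_{\ell,w}(u)+c(x)\big)=\xi'_k\big(T'^{\,c(x)}\Phi x\big).$$
By the mirror image of (6), $\Phi T^{e_i}x=T'^{\,c(x)}\Phi x$. The same argument applies to $\Phi^{-1}$. So $\Phi$ is an orbit equivalence and $c=\kappa(e_i,\cdot)$.

It remains to estimate the information of $c$. If $2\beta_{k+1}\le\eta<2\beta_k$ and $\eta<1$, then (8) and (P4) give
$$\mathsf N_c(\eta)\le\mathsf N_{c_{k+1}}(\eta/2)\le4M_k/\eta^2.$$
The function $\mathsf N_c$ is bounded away from $\eta=0$. Hence, for a finite constant $C$,
$$\int_0^1\omega(4\log\mathsf N_c)\,d\eta\le C+\sum_k2\beta_k\,\omega(8\log(4M_k))+\int_0^1\omega\big(16\log(1/\eta)\big)\,d\eta.$$
This is finite by (P5) and because $\omega(t)=O(1+t)$. By Lemma 1, $\kappa$ has finite $\omega$-information. By symmetry, $\kappa'$ has finite $\omega'$-information. This proves Theorem B(1) and (a)⇒(b). ∎

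## 4. Entropy is preserved at the threshold

The implication (b)⇒(c) is trivial. For (c)⇒(a), we first show that the cocycle can be recorded cheaply on a hierarchy of grids. Given powers of two $1=R_0<R_1<\cdots$, put
$$V_j(x)=\big(\kappa(g,x):g\in R_j\mathbb Z^n\cap[0,R_{j+1})^n\big).$$

**Lemma 4.** *Suppose $\omega(t)/t^{1/n}\to\infty$. There are scales $R_j$ and numbers $1\le\tau_0\le\tau_1\le\cdots\to\infty$, depending only on $\omega$ and $n$, with the following property. For every $\mathbb Z^m$-valued cocycle $\kappa$ of a $\mathbb Z^n$-action with finite $\omega$-information, there are sets $E_j\subset X$ such that*
$$\sum_j\mu(X\setminus E_j)\le\frac14,\qquad \sum_j\tau_jR_{j+1}^{-n}H(V_j^{E_j})<\infty. \tag{9}$$

*Proof.* It suffices to make both series converge. We can then replace finitely many $E_j$ by sets of nearly full measure on which $V_j$ takes finitely many values. Write $I_i=I_{\kappa(e_i,\cdot)}$.

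*Case $n\ge2$.* Take $R_j=2^j$. Put $\psi(s)=\inf_{t\ge s}\omega(t)/t^{1/n}$, and define
$$\tau_0=1,\qquad\tau_j=\min\big(\tfrac32\tau_{j-1},\ 1+\psi(2^{n(j-1)})\big).$$
This sequence is nondecreasing and tends to infinity.

By the cocycle identity, $V_j(x)$ is determined by the values $\kappa(e_i,T^gx)$ on the $O(2^j)$ unit edges $(g,g+e_i)$ in the one-skeleton of the cube $[0,2^j]^n$. Let $E_j$ be the set where $I_i(T^gx)\le2^{nj}$ on all these edges. Then
$$\mu(X\setminus E_j)\le C2^j\sum_i\mu(I_i^{1/n}>2^j).$$
This is summable because $I_i^{1/n}$ is integrable. By (2) and subadditivity of entropy,
$$H(V_j^{E_j})\le C2^j\sum_i\int_{\{I_i\le2^{nj}\}}(1+I_i)\,d\mu.$$
So it suffices to show that $G(I_i)$ is integrable, where
$$G(t)=(1+t)\sum_{j:\,2^{nj}\ge t}\tau_j2^{(1-n)j}.$$
Successive terms of this sum have ratio at most $3/4$. Thus $G\le8$ on $[0,1]$. For $t>1$, the first index $j$ in the sum satisfies $\tau_j\le1+\omega(t)/t^{1/n}$ and $2^{(1-n)j}\le t^{1/n-1}$. Hence $G(t)\le8(t^{1/n}+\omega(t))$, as required.

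*Case $n=1$.* Take $E_j=X$ and $\tau_j=2^j$. For $t\ge1$, split $\kappa(1,\cdot)$ as the sum of its parts on $\{I_1\le t\}$ and on $\{I_1>t\}$. The first part has at most $e^t$ nonzero values. The target group is abelian, so a sum of $R$ translates of this part takes at most $(R+1)^{e^t}$ values. By (2), the second part has entropy at most $2\int_{\{I_1>t\}}I_1$. Therefore, for large $t$,
$$\frac{H(\kappa(R,\cdot))}{R}\le\frac{e^t\log(R+1)}R+2\Big(\sup_{s>t}\frac s{\omega(s)}\Big)\int\omega(I_1)\,d\mu.$$
For $j\ge1$, choose $t$ so that the supremum is at most $4^{-j}$. Then choose $R=R_j$ so that the first term is at most $4^{-j}$. These choices depend only on $\omega$. We get $H(V_j)/R_{j+1}\le H(\kappa(R_j,\cdot))/R_j=O(4^{-j})$. ∎

**Proof of (c)⇒(a).** Identify $X'$ with $X$ and write $S$ for $T'$, so that $T^gx=S^{\kappa(g,x)}x$. By de la Vallée Poussin's lemma, $\kappa$ has finite $\omega$-information for some gauge with $\omega(t)/t^{1/n}\to\infty$. Apply Lemma 4.

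*A sparse network.* Let $\tilde X=X\times\mathbb Z_2^n$, where $\mathbb Z_2$ is the group of 2-adic integers. Extend $T$ by $T^g(x,z)=(T^gx,z+g)$, and extend $S$ by $S^h(x,z)=T^{\kappa'(h,x)}(x,z)$. The extended actions preserve the product measure and have the same orbits. We lift $E_j$ and $V_j$ to $\tilde X$.

Let $C_j=\{z\equiv0\bmod R_j\}$. This set has measure $R_j^{-n}$ and is independent of $X$. Each $y\in\tilde X$ is uniquely of the form $T^u\rho_j(y)$ with $u\in[0,R_j)^n$ and $\rho_j(y)\in C_j$. The $X$-coordinate of $\rho_j(y)$ has law $\mu$. By Borel–Cantelli, almost every $y$ satisfies $\rho_{j+1}(y)\in E_j$ for all large $j$. Also, in almost every orbit, any two points have the same $\rho_j$ for all large $j$.

Fix $j_0$ and put
$$A=\bigcup_{j\ge j_0}\{y\in C_j:\rho_{i+1}(y)\in E_i\text{ for all }i\ge j\}.$$
Then $A\subset C_{j_0}$, and $A$ meets almost every orbit. Let $\mathcal C$ be the partition generated by $A$ and the variables $V_j^{E_j\cap C_{j+1}}$ for $j\ge j_0$. It is countable modulo null sets, and
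$$H(\mathcal C)\le H(1_A)+\sum_{j\ge j_0}\Big(H_2(R_{j+1}^{-n})+R_{j+1}^{-n}H(V_j^{E_j})\Big).$$
By (9), this tends to zero as $j_0\to\infty$.

For $j\ge j_0$, link each $y\in E_j\cap C_{j+1}$ to the points $T^gy$ with $g\in R_j\mathbb Z^n\cap[0,R_{j+1})^n$. The $\mathcal C$-label of $y$ gives both the $T$-displacement and the $S$-displacement of each of these links. Any two points of $A$ in one orbit are joined by a path of links, through their successive images $\rho_j$. Adding displacements along such paths gives the following symmetric property.

> **(∗)** The $\mathcal C$-name of an orbit, read along either action, determines the displacement in the other action between any two of its points in $A$.

*Comparing entropies.* We deduce $h(T)\le h(S)$ from (∗). The same argument with the roles exchanged gives the reverse inequality.

Let $P$ be a finite partition of $X$ and let $0<\varepsilon<1/4$. Choose $A$ and $\mathcal C$ with $H(\mathcal C)<\varepsilon$. Choose a finite set $F\subset\mathbb Z^n$ such that $T^FA$ has measure greater than $1-\varepsilon$. For a large box $K\subset\mathbb Z^m$, put
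$$P_1(x)=(P(T^gx))_{g\in F},\qquad W(x)=(P_1(S^hx))_{h\in K}.$$
Take an $S$-tower of shape $K$ in $X$ whose base $B$ is independent of $W$ and whose complement has measure less than $\varepsilon/|F|$. Lift it to $\tilde X$.

In each block $S^Ky$ that meets $A$, take the lexicographically first $u\in K$ with $S^uy\in A$, and mark that point with $(u,W(y))$. Let $Q$ record the marks, with value $*$ at unmarked points. Apply (1), with $q$ the product of the uniform law on $K$ and the law of $W$. For large $K$ this gives
$$H(Q)\le H_2(1/|K|)+\frac{\log|K|+H(W)}{|K|}\le h(S)+\varepsilon.$$

By (∗), the $T$-name of $\mathcal C\vee Q$ gives the $S$-displacement from each marked point to each point of $A$ in its orbit. It therefore identifies the points of $A\cap S^KB$ and the values of $P_1$ at them. So it determines $P$ on $T^F(A\cap S^KB)$, a set of measure greater than $1-2\varepsilon$. By Fano's inequality,
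$$h(T,P)\le h(S)+2\varepsilon+H_2(2\varepsilon)+2\varepsilon\log|P|.$$
Let $\varepsilon\to0$ and take the supremum over $P$. This completes the proof of Theorem B(2), and hence of Theorem A. ∎

## 5. Above the threshold

**Proof of Theorem B(3).** Take $R_j$ and $\tau_j$ from Lemma 4. Choose a set $J$ of binary digit positions that is infinite, has infinite complement, and is so sparse that
$$2^{\,n|J\cap[0,\log_2R_{j+1})|}\le\tau_j\quad\text{for all }j. \tag{10}$$

*The action.* Let $D=\bigoplus_{p\notin J}(\mathbb Z/2)^n$. For $g\in\mathbb Z^n$ and almost every $z\in\mathbb Z_2^n$, the digits of $z+g$ and $z$ differ in finitely many places. Let $\sigma(g,z)\in D$ be their digitwise difference at the positions outside $J$. This is a cocycle. On $X=\mathbb Z_2^n\times[0,1]^D$, with the product measure, define
$$T^g(z,w)=\big(z+g,\ w(\,\cdot+\sigma(g,z))\big),\qquad a(z,w)=w(0).$$

The action is free. Its orbits are those of the group of all finite digit changes, acting diagonally. That group acts ergodically on $\mathbb Z_2^n$, and weakly mixingly on $[0,1]^D$ because $D$ is infinite. So $T$ is ergodic.

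For fixed $z$, the map $\sigma(\cdot,z)$ takes at most $2^n2^{n|[0,p)\setminus J|}=o(2^{np})$ values on $[0,2^p)^n$. Hence every finite-valued function of $a$ has zero entropy relative to the odometer factor $\mathbb Z_2^n$. That factor has zero entropy, and together with the translates of $a$ it generates. So $h(T)=0$.

Let $\Lambda\subset\mathbb Z_{\ge0}^n$ consist of the vectors whose coordinates have digit zero at every position in $J$. If $g\ne g'$ belong to $\Lambda$, then in some coordinate their lowest differing digit has a position outside $J$. The same digit distinguishes $z+g$ from $z+g'$. Thus $\sigma(\cdot,z)$ is injective on $\Lambda$, and the variables $(a\circ T^g)_{g\in\Lambda}$ are independent and uniform.

*The obstruction.* Suppose $\Phi$ is an orbit equivalence from $X$ to an odometer, that is, an inverse limit of finite transitive actions, and that $\kappa$ has finite $\omega$-information. Take $E_j$ as in Lemma 4, and let $C$ be the value of the second series in (9).

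Put $\Lambda_l=\Lambda\cap[0,R_l)^n$. For $g\in\Lambda_l$, let $g_j$ be $g$ rounded down to $R_j\mathbb Z^n$, so that $g_0=g$ and $g_l=0$. For $j<l$, the number of distinct $g_{j+1}$ is $|\Lambda_l|/|\Lambda_{j+1}|$. By (10), this is at most $|\Lambda_l|\tau_jR_{j+1}^{-n}$. So the family
$$\mathcal V=\big(V_j^{E_j}(T^{g_{j+1}}x)\big)_{g\in\Lambda_l,\ j<l}$$
has entropy at most $C|\Lambda_l|$. For each $g\in\Lambda_l$, it determines
$$\kappa(g,x)=\sum_{j<l}\kappa(g_j-g_{j+1},T^{g_{j+1}}x)$$
with probability at least $3/4$.

Let $P=\lfloor qa\rfloor$ for a positive integer $q$. There is a finite factor $Q$ of the odometer such that $P$ agrees with a function of $Q\circ\Phi$ with probability at least $3/4$. The value $Q(\Phi T^gx)$ is determined by $Q(\Phi x)$ and $\kappa(g,x)$. Hence each $P(T^gx)$ with $g\in\Lambda_l$ can be guessed from $\mathcal V$ and $Q(\Phi x)$, with error probability at most $1/2$. By independence and Fano's inequality,
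$$|\Lambda_l|\log q\le\log|Q|+C|\Lambda_l|+|\Lambda_l|\big(\log2+\tfrac12\log q\big).$$
Letting $l\to\infty$ gives $\log q\le2C+2\log2$. This is false for large $q$. ∎

**Proof of Corollary C.** Part 1 follows from Theorem A, and from Theorem B(3) with $\omega(t)=t$ applied on a side of rank at least two.

Number $\mathbb Z^m$ by increasing length, so that $r(v)\le(2|v|+1)^m$. By Lemma 1, a $(\log(1+t))^p$-integrable cocycle has finite $t^p$-information for $0<p\le1$. With Theorem B(2), this proves part 3.

In part 2, transitivity for $\mathbb Z$-actions follows from Theorem A. For the failure of transitivity, take the action $T$ just constructed, with $n=2$ and $\omega(t)=t$. Interleaving digits is an orbit equivalence between the odometers $\mathbb Z_2^2$ and $\mathbb Z_2$ whose cocycles lie in $L^p$ for $p<1/2$ (see [DKLT] or [Ji, Theorem 1.6]). It is therefore Shannon.

Lifting its cocycle to $X$ gives a free ergodic $\mathbb Z$-action $U$ that is Shannon orbit equivalent to $T$. By Theorem B(2), $h(U)=0$. By Theorem A, $U$ is Shannon orbit equivalent to the odometer $\mathbb Z_2$. By Theorem B(3), $T$ is not. ∎

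## 6. Proof of Theorem D

By the Ornstein–Weiss theorem [OW1], we may assume that $Y=\{0,1\}^{\mathbb N}$ with the uniform product measure, and that the $\Gamma$-orbits are the orbits of the group $D=\bigoplus_{\mathbb N}\mathbb Z/2$ of finite digit changes. Let $D_p$ be the subgroup supported on $[0,p)$.

Every ergodic $D$-action $X$ extending $Y$ carries a free ergodic $\Gamma$-action with the same orbits. It is obtained by lifting the cocycle $\Gamma\times Y\to D$. An orbit equivalence $\Phi:X\to Y$ gives second actions of $\Gamma$ and $D$ on $X$, written $d*x=\Phi^{-1}(d\,\Phi x)$.

Say that $\Phi$ has *bound $k$* if both of its cocycles satisfy $\int\varphi(|\kappa(s,\cdot)|/k)\le k$ for all $s$ in a fixed finite symmetric generating set of $\Gamma$. If both cocycles are $\varphi$-integrable, then $\Phi$ has bound $k$ for all large $k$.

**Uniformity.** *Given $p$, $k$ and $\eta>0$, there is $p'>p$, independent of $X$ and $\Phi$, such that whenever $\Phi$ has bound $k$,*
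$$D_px\subset D_{p'}*x\quad\text{and}\quad D_p*x\subset D_{p'}x$$
*outside a set of measure $\eta$.*

To see this, let $\Gamma_r$ be the ball of radius $r$ in $\Gamma$. Choose $r$, then $r'$, then $p'$, so that each inclusion in
$$D_px\subset\Gamma_rx\subset\Gamma_{r'}*x\subset D_{p'}*x$$
fails with probability at most $\eta/6$. The first and third inclusions involve only the fixed cocycles on $Y$. The second is uniform by the cocycle identity and the estimate $\mu(|\kappa(s,\cdot)|\ge t)\le k/\varphi(t/k)$. The other assertion is symmetric.

**The extension.** Let $\Sigma_k=\{0,1\}^k$, with a fixed linear order. We choose intervals $J_{k,a}\subset\mathbb N$ of length $k$, for $k\ge1$ and $a\in\Sigma_{k+1}$. They are placed from left to right in the lexicographic order of $(k,a)$.

Having placed $J_{k,a}=[p^--k,p^-)$, use uniformity to choose $p^-<p<p^+$ such that
$$G_{k,a}=\{x:D_{p^-}x\subset D_p*x\subset D_{p^+}x\}$$
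has measure at least $1-4^{-k}$, for every $X$ and every $\Phi$ with bound $k$. Start the next interval at $p^+$. Let $q_k$ be the left endpoint of the first interval of level $k$.

Now define
$$X=\{(y,a_1,a_2,\dots): y\in Y,\ a_k\in\Sigma_k,\ a_k=y|_{J_{k,a_{k+1}}}\text{ for all }k\}.$$
Give $X$ the measure $\mu$ under which $\zeta_l=(y|_{[0,q_l)},a_l)$ is uniform for each $l$. These laws are consistent, because for each fixed $a_{l+1}$, uniform digits on $[0,q_{l+1})$ make $\zeta_l$ uniform.

An element of $D_{q_l}$ acts by changing $y$, keeping $a_l,a_{l+1},\dots$ fixed, and recomputing $a_{l-1},\dots,a_1$. This defines a measure-preserving $D$-action extending $Y$. It is ergodic, because averaging a function of $\zeta_l$ over $D_{q_{l+1}}$ gives a constant.

For $k\le l$, the $D_{q_l}$-name of $\zeta_k$ is determined by $\zeta_l$, which has $q_l+l=o(2^{q_l})$ bits. So the $D$-action has entropy zero. By the theorem of Rudolph and Weiss [RW], free ergodic actions of amenable groups with the same orbits have the same entropy relative to any factor on which the orbit cocycles are measurable. Thus the $\Gamma$-action on $X$ has zero entropy relative to $Y$. By the entropy addition formula [WZ], it has the same entropy as $Y$.

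**The obstruction.** Suppose $\Phi:X\to Y$ has bound $k$ for all $k\ge k_0$. Let $\lambda$ be a coupling of $\mu$ with itself that is invariant under the diagonal $*$-action of $D$. Write $a_k$ and $a'_k$ for $a_k(x)$ and $a_k(x')$. We claim that for $k\ge k_0$,
$$\lambda(a_k=a'_k,\ a_{k+1}\ne a'_{k+1})\le10\cdot2^{-k}. \tag{11}$$

Fix $a\in\Sigma_{k+1}$, with its numbers $p^-<p<p^+$. Put $G=G_{k,a}$ and $G_0=G\cap\{a_{k+1}=a\}$. We use two observations.

- The intersection of $G_0$ with any orbit $D_p*x$ is a union of $D_{p^-}$-orbits. On each of these, $a_k$ is exactly uniform, since $J_{k,a}\subset[0,p^-)$.
- If $x'\in G$ and $a_{k+1}(x')>a$, then $a_k$ is read from digits at positions at least $p^+$. So $a_k$ is constant on $D_{p^+}x'$, and hence on $D_p*x'$.

Averaging over the diagonal $*$-action of $D_p$ therefore gives
$$\lambda\big(x\in G_0,\ x'\in G,\ a'_{k+1}>a,\ a_k=a'_k\big)\le2^{-k}\mu(G_0).$$
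Dropping the conditions $x,x'\in G$ adds at most $2\cdot4^{-k}$. Sum over the $2^{k+1}$ values of $a$, and then exchange $x$ and $x'$. This proves (11). Consequently,
$$\lambda(a_k=a'_k)\le\lambda(a_l=a'_l)+20\cdot2^{-k}\qquad(l>k\ge k_0). \tag{12}$$

Let $\lambda_r$ be $\mu\times\mu$ conditioned on the event that $\Phi x$ and $\Phi x'$ have the same first $r$ digits. It is an invariant coupling of the required kind. Since $\lambda_r\le2^r\mu\times\mu$, we have $\lambda_r(a_l=a'_l)\le2^{r-l}$. Letting $l\to\infty$ in (12) gives
$$\lambda_r(a_k=a'_k)\le20\cdot2^{-k}\quad\text{for every }r.$$
On the other hand, the digits of $\Phi x$ generate the $\sigma$-algebra of $X$. By martingale convergence, $\lambda_r(a_k=a'_k)\to1$ as $r\to\infty$. This is a contradiction for $k\ge\max(k_0,5)$. ∎
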